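\documentclass[11pt]{article}
\usepackage{mathtools,amssymb,amsthm,fullpage}
\usepackage[noend]{algpseudocode}
\usepackage{algorithm}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\explore}{\textsf{Explore}}
\newcommand{\probe}{\textsf{Probe}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Testing, Partitioning, and Estimating in Minor-Free Graphs\\ with $\tilde O(1/\eps^2)$ Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

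\begin{document}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, the query complexity of two basic problems on bounded-degree graphs that exclude a fixed minor. First, the size of a maximum independent set, a minimum dominating set, a maximum matching, or any other additive Lipschitz parameter can be estimated to within $\eps n$ with $\tilde O(1/\eps^2)$ queries. Second, there is a partition oracle that cuts $\eps n$ edges and returns the part of a random vertex after $\tilde O(1/\eps^2)$ queries in expectation. Both problems require $\Omega(1/\eps^2)$ queries. We also test planarity, and other minor-closed properties, with $\tilde O(1/\eps^2)$ queries. The previous general bounds for these problems, due to Kumar, Seshadhri, and Stolman (STOC 2019, FOCS 2021), are polynomials of high degree.
\end{abstract}

\section{Introduction}

A graph is \emph{$H$-minor-free} if $H$ cannot be obtained from it by deletions and edge contractions. Planar graphs are the main example. By the separator theorem~\cite{AST90}, a minor-free graph with $n$ vertices and bounded degree breaks into components of size $O(1/\eps^2)$ after the removal of $\eps n$ edges.

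Three problems in sublinear algorithms rest on this fact. A \emph{partition oracle}~\cite{HKNO09} provides local access to such a decomposition. An \emph{estimator} approximates a parameter of a minor-free graph, such as its independence number, to within $\eps n$. A \emph{tester} for planarity distinguishes planar graphs from graphs that are far from planar. We ask whether these problems can be solved for roughly the price of reading one component of the decomposition.

\paragraph{The model.}
We use the bounded-degree model of Goldreich and Ron~\cite{GR02}. The algorithm knows $n$ and a bound $d$ on the degrees. A query $(v,i)$ returns the $i$-th neighbor of $v$ or reports that there is none. We regard $d$ and the excluded minor as constants, and $\tilde O$ hides powers of $\log\frac1\eps$.

\paragraph{State of the art.}
The best general bounds known to us are those of Kumar, Seshadhri, and Stolman. They gave the first tester for minor-closed properties with $\mathrm{poly}(1/\eps)$ queries~\cite{KSS19}, with a bound of roughly $\eps^{-42}$. They then gave the first partition oracle with $\mathrm{poly}(1/\eps)$ queries~\cite{KSS21}, with a much larger exponent. Calling that oracle at $O(1/\eps^2)$ random vertices yields estimators.

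\subsection{Our results}

We estimate every additive Lipschitz parameter of a minor-free graph with $O(\eps^{-2}\log^8\frac1\eps)$ queries in total (Theorem~\ref{thm:estimate}). For independent set, vertex cover, dominating set, matching, and maximum cut, this is optimal up to the logarithmic factor.

The estimator builds on a new partition oracle (Theorem~\ref{thm:oracle}). A call at a uniformly random vertex makes $O(\eps^{-2}\log^6\frac1\eps)$ queries in expectation. This is again optimal up to the logarithmic factor. Every call makes at most $\tilde O(\eps^{-3})$ queries.

We also test planarity, and $H$-minor-freeness for every connected $H$, with $O(\eps^{-2}\log^6\frac1\eps)$ queries (Theorem~\ref{thm:tester}). The same bound holds for every minor-closed property when $n\ge\eps^{-4}$ (Appendix~\ref{app:general}).

Two questions remain open. We do not know whether the oracle can make $\tilde O(\eps^{-2})$ queries in the worst case. We also do not claim that the tester is optimal: our lower bound for planarity is only $\Omega(\frac1\eps\log\frac1\eps)$. All lower bounds are in Theorem~\ref{thm:lower}.

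\subsection{Prior work}

Benjamini, Schramm, and Shapira~\cite{BSS10} proved that minor-closed properties can be tested with a number of queries independent of $n$. Hassidim, Kelner, Nguyen, and Onak~\cite{HKNO09} introduced partition oracles and obtained the bound $2^{\mathrm{poly}(1/\eps)}$ for all three problems. Levi and Ron~\cite{LR15} improved it to $(1/\eps)^{O(\log(1/\eps))}$. The idea of attacking these problems with truncated diffusions comes from~\cite{KSS19,KSS21}.

Our starting point is the edge connectedness tester of Palit, Pallavoor, Raskhodnikova, and Varma~\cite{PPRV26}. They assign a \emph{quality} to each vertex and show that far graphs have large average quality. A local routine, which is charged for the edges it touches and not for its running time, exposes a vertex at a cost inversely proportional to its quality. The work investment strategy (see~\cite{BRY14}) then combines many cheap explorations with a few expensive ones. We carry this scheme over to minor-free graphs, with a different routine and a different notion of quality.

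Several other tools are borrowed. Our routine computes $\ell_1$-regularized PageRank~\cite{ACL06,FRSCM19}, a relative of the divisible sandpile~\cite{LP09}. We use the spreading weights of Kelner, Lee, Price, and Teng~\cite{KLPT11}, which Lee~\cite{Lee21} applied to random walks. Our smoothness bound is a Caccioppoli inequality, close in spirit to the entropy method of~\cite{BDKY15}. We also use correlated sampling~\cite{KT02}, the sampling argument of Clarkson and Shor~\cite{CS89}, the extraction of minors from disjoint paths as in~\cite{BLR10}, and multilevel Monte Carlo~\cite{Gil08}.

\subsection{Technical overview}

The routine \explore\ starts at a vertex $v$ and reads at most $k$ adjacency lists. It returns an approximation $x_v$ to the endpoint distribution of a random walk of length about $t$. We observe that $x_v(z)$ satisfies a subharmonicity inequality \emph{as a function of the starting vertex $v$}. Consequently, in every graph, the thresholded vectors of adjacent vertices are at $\ell_1$ distance $\tilde O(1/\sqrt t)$ on average. Correlated sampling turns these vectors into a partition with few cut edges, provided that they keep a constant fraction of their mass. In a minor-free graph, only an $O(t/k)$ fraction of them fail to do so.

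For the tester, the quality of $v$ is about $1/t$, where $t$ is the first scale at which exploring from $v$ loses its mass or finds a violation. We show that far graphs have average quality $\tilde\Omega(\eps^2)$. Scale $t$ costs $\tilde O(t)$ queries on average in a minor-free graph, so work investment gives $\tilde O(\eps^{-2})$ queries.

For the oracle, listing a part takes up to $k$ explorations of size $k$. We prove that these explorations overlap so much that their union has average size $\tilde O(k)$. If they did not, we could build a large clique minor out of conditioned random walks.

For the estimator, we invest work across scales once more. The difference between the estimates at sizes $k$ and $k/2$ costs $\tilde O(k)$ queries to sample and has variance $\tilde O(1/k)$. Each scale therefore needs only $\tilde O(\eps^{-2})$ queries.

\section{Preliminaries}

The input $G=(V,E)$ is a simple graph with $n$ vertices and maximum degree at most $d$. Excluding a fixed minor implies excluding some clique $K_h$, so we work with $K_h$-minor-free graphs. Hidden constants depend on $d$ and $h$. We assume that $\eps$ is below a sufficiently small constant, and $\log$ has base $2$. To \emph{read} a vertex is to query its adjacency list. Answers are cached, so reading a set $U$ costs at most $d|U|$ queries.

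\begin{definition}[Tester]
A graph is \emph{$\eps$-far} from a property $\Pi$ if more than $\eps n$ edges must be changed to obtain a graph in $\Pi$. An \emph{$\eps$-tester} accepts graphs in $\Pi$ and rejects $\eps$-far graphs, each with probability at least $2/3$.
\end{definition}

\begin{definition}[Partition oracle]
An \emph{$\eps$-partition oracle} has query access to a $K_h$-minor-free graph $G$ and to a random string shared by all calls. On input $v$, it returns the part $\cP(v)$ of a partition $\cP$ of $V$ that depends only on $G$ and the string. The parts are connected, their sizes are bounded independently of $n$, and the expected number of edges between different parts is at most $\eps n$.
\end{definition}

Let $\delta_v$ be the indicator vector of $v$, and let $\one$ be the all-ones vector. Inequalities between vectors are coordinatewise. The Laplacian and the energy are
\[
(\Delta g)(v)=\sum_{w\sim v}\big(g(v)-g(w)\big),\qquad \cE(g)=\sum_{vw\in E}\|g(v)-g(w)\|_2^2,
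\]
where $g$ may take values in a Euclidean space. For $t>0$, let $A=I+t\Delta$. This matrix is symmetric and positive definite, has nonpositive off-diagonal entries, and satisfies $A\one=\one$. For $D\subseteq V$, let $R_D$ be the inverse of the principal submatrix of $A$ on $D$, padded with zeros. We write $R=R_V$.

\begin{fact}[Minimum principle]\label{fact:min}
The matrix $R_D$ is symmetric and nonnegative, and $R_D(z,z)>0$ for $z\in D$. The rows and columns of $R$ sum to $1$. If $g\ge0$ and $Ag\ge s$, then $g\ge R_Ds$ for every $D$.
\end{fact}

\begin{proof}
Suppose that $u\ge0$ outside $D$ and $Au\ge0$ on $D$. Then $u\ge0$, because a negative minimum at $v\in D$ would give $(Au)(v)\le u(v)<0$. Apply this to $u=R_D\delta_z$ and to $u=g-R_Ds$. The other statements follow from the properties of $A$ listed above.
\end{proof}

\section{Planarity tester}\label{sec:tester}

This section gives a tester for planarity and similar properties. The lemmas proved here are also used in the next two sections.

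\begin{theorem}\label{thm:tester}
Let $\Pi$ be a class of $K_h$-minor-free graphs that contains $K_1$ and is closed under induced subgraphs and disjoint unions. Then $\Pi$ has an $\eps$-tester that makes $O(\eps^{-2}\log^6\frac1\eps)$ queries.
\end{theorem}

\subsection{The local routine}

The following lemma is standard. Appendix~\ref{app:explore} contains a proof.

\begin{lemma}\label{lem:explore}
There is a deterministic algorithm \explore\ that takes $t,\tau>0$ and a vector $\sigma\ge0$, and outputs a set $D$ and the vector $x=R_D(\sigma-\tau\one)$. It reads only the vertices of $D$. The vector $x$ is nonnegative with support exactly $D$, and
\[
|D|\le\|\sigma\|_1/\tau,\qquad 0\le\sigma-Ax\le\tau\one.
\]
\end{lemma}

Given $t>0$ and $k\ge16$, put $\tau=1/k$. Let $D_v$ and $x_v$ be the output for $\sigma=\delta_v$, and define
\[
F_v(z)=\max\{x_v(z)-2\tau,\,0\}.
\]
We add the superscript $t,k$ when these parameters vary.

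\begin{lemma}\label{lem:basic}
The following hold for all vertices $v,z$ of every graph.
\begin{enumerate}
\item[(a)] $v\in D_v$ and $|D_v|\le k$. If $t\le t'$ and $k\le k'$, then $D_v^{t,k}\subseteq D_v^{t',k'}$.
\item[(b)] $R(v,z)-\tau\le x_v(z)\le R(v,z)$. In particular, $|x_v(z)-x_z(v)|\le\tau$.
\item[(c)] The function $y(w)=x_w(z)$ satisfies $Ay\le\delta_z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $x_v(v)=0$, then $(\delta_v-Ax_v)(v)\ge1>\tau$, which is impossible. The size bound is part of Lemma~\ref{lem:explore}. Let $x'=x_v^{t',k'}$ and $g=(t'/t)x'$. Then $(I+t\Delta)g\ge(I+t'\Delta)x'\ge\delta_v-\tau\one$. Fact~\ref{fact:min} gives $g\ge x_v^{t,k}$, and the inclusion of supports follows.

(b) We have $x_v=R\delta_v-R(\delta_v-Ax_v)$, and the subtracted vector lies between $0$ and $\tau\one$. The second statement follows from the symmetry of $R$.

(c) Fix $v$, put $D=D_v$, and let $g(w)=R_D(z,w)-\tau(R_D\one)(z)$. Fact~\ref{fact:min}, applied to $x_w$, gives $y(w)\ge g(w)$ for every $w$. Equality holds at $w=v$. Since the off-diagonal entries of $A$ are nonpositive and $v\in D$,
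\[
(Ay)(v)\le(Ag)(v)=\delta_z(v)-\tau(R_D\one)(z)\le\delta_z(v).\qedhere
\]
\end{proof}

For an edge $e=vw$, write $\gamma(e)=\|F_v-F_w\|_1$.

\begin{lemma}[Smoothness]\label{lem:smooth}
Let $\lambda=\ln k$. For every graph and every $\eta:V\to\mathbb R_{\ge0}$,
\[
\sum_{vw\in E}\max\{\eta(v),\eta(w)\}^2\,\gamma(vw)^2\le\frac{4\lambda}{t}\|\eta\|_2^2+16(\lambda+1)^2\,\cE(\eta).
\]
In particular, $\sum_e\gamma(e)^2\le4\lambda n/t$.
\end{lemma}

\begin{proof}
Fix $z$. Let $y(w)=x_w(z)\in[0,1]$ and $\ell(w)=\ln\max\{y(w)/(2\tau),1\}\in[0,\lambda]$. Lemma~\ref{lem:basic}(c) implies $t\Delta y\le\delta_z$. Taking the inner product with the nonnegative function $\eta^2\ell$ gives
\begin{equation}\label{eq:test}
\sum_{vw\in E}T_z(vw)\le\frac{\lambda\,\eta(z)^2}{t},\quad\text{where }
T_z(vw)=\big(y(v)-y(w)\big)\big(\eta(v)^2\ell(v)-\eta(w)^2\ell(w)\big).
\end{equation}
Consider an edge, and name its ends so that $y(v)\ge y(w)$. Put
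\[
m_z=y(v),\quad b_z=F_v(z)-F_w(z),\quad M=\max\{\eta(v),\eta(w)\},\quad a=|\eta(v)-\eta(w)|.
\]
Suppose that $m_z>2\tau$. Then $\ell(v)-\ell(w)=\ln\frac{m_z}{m_z-b_z}\ge b_z/m_z$. Also $y(v)-y(w)\ge b_z$, with equality if $\ell(w)>0$. The second factor of $T_z$ equals $\eta(v)^2(\ell(v)-\ell(w))+\ell(w)(\eta(v)^2-\eta(w)^2)$. Using $|\eta(v)^2-\eta(w)^2|\le2Ma$ and $0\le b_z\le m_z$, we get
\[
T_z(vw)\ge\frac{\eta(v)^2b_z^2}{m_z}-2\lambda Mab_z
\ge\frac{M^2b_z^2}{m_z}-2(\lambda+1)Mab_z
\ge\frac{M^2b_z^2}{2m_z}-2(\lambda+1)^2a^2m_z.
\]
If $m_z\le2\tau$, then $T_z(vw)=b_z=0$, so the final bound still holds, with $0/0=0$.

Now sum over $z$. By Lemma~\ref{lem:basic}(b), $\sum_zm_z\le\|x_v\|_1+\|x_w\|_1\le2$. By Cauchy--Schwarz, $\gamma(vw)^2=(\sum_zb_z)^2\le2\sum_zb_z^2/m_z$. Hence
\[
\sum_zT_z(vw)\ge\tfrac14M^2\gamma(vw)^2-4(\lambda+1)^2a^2.
\]
Summing over the edges and applying~\eqref{eq:test} proves the first statement. The second is the case $\eta=\one$.
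\end{proof}

We next show that most vectors $F_v$ have large mass when $G$ is minor-free. We need two published results. The first is the bound on spreading weights behind the eigenvalue theorem of~\cite{KLPT11}, where it is proved even for the average distance within a set.

\begin{fact}[\cite{KLPT11}]\label{fact:klpt}
For every $h$ there are $c_0,r_0>0$ with the following property. For every $K_h$-minor-free graph on $n$ vertices and every integer $r\ge r_0$, there is $\omega:V\to\mathbb R_{\ge0}$ with $\sum_v\omega(v)^2\le n$ such that every set of $r$ vertices contains two vertices between which every path has total vertex weight at least $c_0\sqrt r$.
\end{fact}

\begin{fact}[Padded decompositions~\cite{KPR93,FT03}]\label{fact:kpr}
For every $h$ there is $c_1>0$ with the following property. Let $\dist$ be the shortest-path distance of a $K_h$-minor-free graph with positive edge lengths, and let $\Lambda>0$. There is a random partition $\cQ$ into sets of $\dist$-diameter at most $\Lambda$ such that, for every $v$, the ball of radius $c_1\Lambda$ around $v$ lies in one part with probability at least $1/2$.
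\end{fact}

\begin{lemma}[Localization]\label{lem:local}
Let $G$ be $K_h$-minor-free. For all $t>0$ and $k\ge16$, there is $\eta\ge0$ such that $\eta(v)\ge1$ whenever $\|F_v\|_1<\frac12$, and
\[
\tfrac1t\|\eta\|_2^2+\cE(\eta)=O(n/k).
\]
In particular, only $O(nt/k)$ vertices have $\|F_v\|_1<\frac12$.
\end{lemma}

\begin{proof}
Let $r=\lfloor k/12\rfloor$. We first construct unit vectors $\psi(v)$ such that $\cE(\psi)=O(n/k)$ and each set $U_v=\{u:\langle\psi(u),\psi(v)\rangle\ne0\}$ has at most $r$ elements. If $r<r_0$, take $\psi(v)=\delta_v$.

Otherwise, take $\omega$ from Fact~\ref{fact:klpt} and give each edge $vw$ length $\omega(v)+\omega(w)+1$. The squared lengths sum to $O(n)$. Let $\Lambda=c_0\sqrt r/3$, so that every ball of radius $\Lambda$ has fewer than $r$ vertices. Apply Fact~\ref{fact:kpr}. Let $\chi(v)$ have one coordinate for each outcome $\cQ$ and each $S\in\cQ$, equal to
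\[
\sqrt{\Pr[\cQ]}\cdot\min\Big\{1,\frac{\dist(v,V\setminus S)}{c_1\Lambda}\Big\}.
\]
Then $\|\chi(v)\|_2^2\ge1/2$. For each $\cQ$, only the part containing $v$ can have a nonzero coordinate. It follows that $\|\chi(v)-\chi(w)\|_2^2\le2\dist(v,w)^2/(c_1\Lambda)^2$, and that $\chi(u)\perp\chi(v)$ when $\dist(u,v)>\Lambda$. Normalizing these vectors increases distances by at most a constant factor, and gives $\psi$.

Let $\xi=\psi-R\psi$ and $\eta(v)=4\|\xi(v)\|_2$. By Lemma~\ref{lem:basic}(b),
\[
\|F_v\|_1\ge\sum_{u\in U_v}\big(R(v,u)-3\tau\big)\ge\langle\psi(v),(R\psi)(v)\rangle-\tfrac14\ge\tfrac34-\|\xi(v)\|_2.
\]
Thus $\|F_v\|_1<\frac12$ implies $\eta(v)\ge1$. Every eigenvalue $\mu\ge0$ of $\Delta$ satisfies $(\frac1t+\mu)(\frac{t\mu}{1+t\mu})^2\le\mu$. Expanding each coordinate of $\psi$ in an eigenbasis gives $\frac1t\sum_v\|\xi(v)\|_2^2+\cE(\xi)\le\cE(\psi)$. Finally, $\cE(\eta)\le16\cE(\xi)$ by the triangle inequality.
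\end{proof}

The last tool converts vectors at several scales into a partition.

\begin{lemma}[Rounding]\label{lem:round}
Suppose that each vertex $v$ has a nonnegative vector $a_{v,i}$ for each level $i$ in a finite set of integers. Suppose that some level satisfies $\|a_{v,i}\|_1\ge\frac14$, and let $i(v)$ be the largest such level. Then each $v$ can choose a label $c(v)$, using only its own vectors and shared randomness, so that
\[
\Pr[c(v)=(i,j)]\le4a_{v,i}(j),\qquad
\Pr[c(v)\ne c(w)]\le8\sum_{i\ge i(v)}\|a_{v,i}-a_{w,i}\|_1.
\]
\end{lemma}

\begin{proof}
Give each coordinate $j$ an independent exponential variable $X_j$ of mean $1$. The \emph{winner} of a nonzero vector $a\ge0$ is the coordinate minimizing $X_j/a(j)$. It equals $j$ with probability $a(j)/\|a\|_1$. If $a(j),b(j)>0$, then $j$ wins for both $a$ and $b$ with probability
\[
\Big(\sum_l\max\Big\{\frac{a(l)}{a(j)},\frac{b(l)}{b(j)}\Big\}\Big)^{-1}\ge\frac{\min\{a(j),b(j)\}}{\sum_l\max\{a(l),b(l)\}}.
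\]
Summing over $j$ shows that the two winners differ with probability at most $\|a-b\|_1/\|a\|_1$.

Append to $a_{v,i}$ a dummy coordinate of value $\max\{\frac14-\|a_{v,i}\|_1,0\}$. All norms are now at least $\frac14$, and $\ell_1$ distances at most double. Compute winners at each level. Set $c(v)=(i,j)$, where $i$ is the highest level whose winner $j$ is not the dummy. This level is at least $i(v)$. If $v$ and $w$ have the same winners at all levels $i\ge i(v)$, they get the same label. A union bound finishes the proof.
\end{proof}

\subsection{The tester}

From now on, let $t_i=2^i/(4d)$. In this subsection, let
\[
L=\lceil\log\tfrac1\eps\rceil,\qquad \cK=\{2^4,2^5,\dots,2^{3L}\},\qquad \beta=c\,\eps^2/L^4,
\]
where $c>0$ is a small constant fixed in Claim~\ref{clm:quality}. Since $\eps$ is small, $\lceil\log(2/\beta)\rceil\le3L$.

\begin{algorithm}[h]
\caption{Tester for $\Pi$}\label{alg:tester}
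\begin{algorithmic}[1]
\Procedure{\probe}{$v,i$}
\State Try $k\in\cK$ in increasing order until $\|F_v^{t_i,k}\|_1\ge\frac12$; \textbf{fail} if no $k$ works\label{step:mass}
\State Sample $z$ with probability proportional to $F_v^{t_i,k}(z)$
\State \textbf{Pass} if $G[D_z^{t_i,k}]\in\Pi$, and \textbf{fail} otherwise\label{step:check}
\EndProcedure
\For{$i=0$ to $\lceil\log(2/\beta)\rceil$}
\State Run $\probe(v,i)$ for $s_i=\lceil8/(2^i\beta)\rceil$ independent uniform vertices $v$
\EndFor
\State \textbf{Accept} if all probes pass, and \textbf{reject} otherwise
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:tester}]
\emph{Rejection of far graphs.}
Let $G$ be $\eps$-far from $\Pi$. It need not be minor-free.

\begin{definition}[Quality]
Let $b(v)$ be the smallest $i\in\{0,\dots,3L\}$ for which $\probe(v,i)$ fails with probability greater than $\frac12$, or $3L+1$ if there is none. The \emph{quality} of $v$ is $q(v)=2^{-b(v)}$.
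\end{definition}

\begin{claim}\label{clm:quality}
The average quality $\bar q$ is at least $\beta$.
\end{claim}

\begin{proof}
For $0\le i\le3L$, define a vector indexed by $\cK\times V$ by
\[
a_{v,i}(k,z)=\begin{cases}F_v^{t_i,k}(z)&\text{if }G[D_z^{t_i,k}]\in\Pi,\\0&\text{otherwise.}\end{cases}
\]
Also let $a_{v,-1}=\delta_v$. If $\probe(v,i)$ passes with probability at least $\frac12$, then $\|a_{v,i}\|_1\ge\frac14$. So Lemma~\ref{lem:round} applies, with $i(v)\ge b(v)-1$.

Delete all edges whose ends have different labels. A label of level $-1$ is held by at most one vertex. A vertex $v$ with label $(i,(k,z))$ has $F_v^{t_i,k}(z)>0$, so it lies in $D_z^{t_i,k}$ by Lemma~\ref{lem:basic}(b). That set induces a graph in $\Pi$. By the closure properties, the remaining graph is in $\Pi$. Hence we always delete more than $\eps n$ edges.

Fix an endpoint $v_e$ of each edge $e$. At most $dn\bar q$ edges have $b(v_e)=0$. The expected number of other deleted edges is at most
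\[
8\sum_{e:\,b(v_e)>0}\ \sum_{i\ge b(v_e)-1}\ \sum_{k\in\cK}\gamma^{t_i,k}(e)
\le8\Big(\sum_e4|\cK|\,q(v_e)\Big)^{1/2}\Big(\sum_{i,k}2^i\sum_e\gamma^{t_i,k}(e)^2\Big)^{1/2}.
\]
Here we used Cauchy--Schwarz and $\sum_{i\ge b(v)-1}2^{-i}\le4q(v)$. The first sum on the right is $O(Ln\bar q)$. The second is $O(L^3n)$ by Lemma~\ref{lem:smooth}. Since $\bar q\le1$, we conclude that $\eps=O(L^2\sqrt{\bar q})$. This proves the claim for a small enough $c$.
\end{proof}

Vertices with $b(v)>\lceil\log(2/\beta)\rceil$ contribute at most $\beta/2$ to $\bar q$. So $\sum_i2^{-i}\Pr_v[b(v)=i]\ge\beta/2$, where $i$ ranges over the levels used by the algorithm. All probes pass with probability at most
\[
\exp\Big(-\tfrac12\sum_is_i\Pr_v[b(v)=i]\Big)\le e^{-2}.
\]

\emph{Acceptance of graphs in $\Pi$.}
Let $G\in\Pi$. No probe fails in Step~\ref{step:check}. By Lemma~\ref{lem:local}, a probe at level $i$ fails in Step~\ref{step:mass} with probability $O(2^{i-3L})$. Since $\sum_is_i2^i=O(L/\beta)$, the algorithm rejects with probability $O(\eps L^5)$, which is below $1/10$.

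\emph{Query complexity.}
Again let $G\in\Pi$. A probe at level $i$ tries a given $k>16$ only if $k/2$ did not work. By Lemma~\ref{lem:local}, this has probability $O(2^i/k)$. Trying $k$ costs $O(k)$ queries, including Step~\ref{step:check}. Thus a probe costs $O(2^iL)$ queries in expectation, and the algorithm costs $O(L^2/\beta)=O(\eps^{-2}L^6)$.

On every input, we stop and reject once the number of queries exceeds ten times this bound. This raises the rejection probability on $\Pi$ by at most $1/10$, and does not lower it on far graphs.
\end{proof}

\section{Partition oracle}\label{sec:oracle}

Throughout this section, $G$ is $K_h$-minor-free.

\begin{theorem}\label{thm:oracle}
There is an $\eps$-partition oracle whose parts have $O(\eps^{-2}\log^4\frac1\eps)$ vertices. A call at a uniformly random vertex makes $O(\eps^{-2}\log^6\frac1\eps)$ queries in expectation. Every call makes $O(\eps^{-3}\log^6\frac1\eps)$ queries and $\mathrm{poly}(1/\eps)$ arithmetic operations.
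\end{theorem}

\subsection{Overlap of explorations}

Fix $t$ and $k$. Let $N(u)=\bigcup\{D_w:u\in D_w\}$ be the union of all explorations that reach $u$.

\begin{lemma}[Overlap]\label{lem:overlap}
$\sum_u|N(u)|=O(nk\log k)$, where the constant does not depend on $t$.
\end{lemma}

The proof uses the following measure of how close $z$ is to $v$:
\[
\theta_z(v)=\max_{D\ni z}\frac{R_D(z,v)}{(R_D\one)(z)}.
\]

\begin{claim}\label{clm:path}
There is $M=O(k\log k)$ such that, whenever $z\in D_w$, there are a connected set $\Gamma\ni w,z$ and a set $C$ of at most $M$ vertices with
\[
\theta_{z'}(v)<\theta_z(v)\quad\text{for all }v\in\Gamma\text{ and }z'\notin C.
\]
\end{claim}

\begin{proof}
Let $D=D_w$ and $\varphi=R_D\delta_z/(R_D\one)(z)$. Then $\varphi\le\theta_z$. The function $\varphi$ vanishes outside $D$, and $A\varphi=0$ on $D\setminus\{z\}$. Since $x_w(z)>0$, we have $\varphi(w)>1/k$.

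\emph{A conditioned walk.}
Start at $w$. From a vertex $v\ne z$, move to each neighbor $v'$ with probability
\[
\frac{t}{1+t\deg(v)}\cdot\frac{\varphi(v')}{\varphi(v)},
\]
and stop at $z$. These probabilities sum to $1$ because $(A\varphi)(v)=0$. The walk stays in $\{\varphi>0\}\subseteq D$. Every vertex of this set other than $z$ has a neighbor with larger $\varphi$, so the walk reaches $z$ almost surely. Let $\Gamma$ be the set of visited vertices.

If $g\ge0$ everywhere and $Ag\ge0$ on $D$, then $g/\varphi$ is a nonnegative supermartingale along the walk. The maximal inequality gives
\begin{equation}\label{eq:max}
\Pr\Big[\max_{v\in\Gamma}\frac{g(v)}{\varphi(v)}\ge a\Big]\le\frac{k\,g(w)}{a}\qquad\text{for all }a>0.
\end{equation}

\emph{Mass leaving $D$.}
For $b\notin D$, let $H_b=t\sum_{u\sim b}R_D\delta_u$. Then $H_b\ge0$, and $AH_b\ge0$ on $D$. At most $dk$ of these functions are nonzero. For $v\in D$, we have
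\begin{equation}\label{eq:sweep}
AR_D\delta_v=\delta_v-\sum_{b\notin D}H_b(v)\,\delta_b.
\end{equation}
The entries of the left side sum to $\|R_D\delta_v\|_1\ge0$, so $\sum_bH_b(v)\le1$.

Define $\nu(b)=\max_{v\in\Gamma}H_b(v)/\varphi(v)$ for $b\notin D$, and $\nu=0$ on $D$. Integrating~\eqref{eq:max} over $1\le a\le4k$ gives $\E\min\{\nu(b),4k\}\le1+kH_b(w)\ln(4k)$. Therefore,
\[
\E\sum_b\min\{\nu(b),4k\}\le dk+k\ln(4k).
\]
By~\eqref{eq:max} with $g=\one$, with probability at least $3/4$ we have $1/\varphi\le4k$ on $\Gamma$, and hence $\nu\le4k$. Combining this with Markov's inequality, we can fix a walk for which $\|\nu\|_1\le2dk+2k\ln(4k)$.

\emph{The set $C$.}
Apply Lemma~\ref{lem:explore} with source $\nu$ and threshold $\frac12$. We get $x^*\ge0$ with $Ax^*\ge\nu-\frac12\one$, supported on at most $2\|\nu\|_1$ vertices. Let $C$ be the union of this support and $D$.

For $v\in\Gamma$, the vector $g=R_D\delta_v+\varphi(v)x^*$ is nonnegative and vanishes outside $C$. By~\eqref{eq:sweep} and the definition of $\nu$, it satisfies $Ag\ge\delta_v-\frac{\varphi(v)}2\one$. For $z'\notin C$ and every $D'\ni z'$, Fact~\ref{fact:min} now gives
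\[
0=g(z')\ge R_{D'}(z',v)-\tfrac{\varphi(v)}2(R_{D'}\one)(z').
\]
Thus $\theta_{z'}(v)\le\varphi(v)/2<\theta_z(v)$.
\end{proof}

We also use a theorem of Mader.

\begin{fact}[\cite{Mad67}]\label{fact:mader}
For every graph $H$ there is $c_H$ such that every graph on $m$ vertices that contains no subdivision of $H$ has at most $c_Hm$ edges.
\end{fact}

\begin{proof}[Proof of Lemma~\ref{lem:overlap}]
Call a pair $\{u,z\}$ of distinct vertices \emph{linked} if $u,z\in D_w$ for some $w$. It suffices to show that there are $O(nM)$ linked pairs. For each linked pair, fix such a $w$ and apply Claim~\ref{clm:path} to both $u$ and $z$. Taking unions gives a connected set $\Gamma_{uz}\ni u,z$ and a set $C_{uz}$ of at most $2M$ vertices.

Put each vertex in a set $Z$ independently with probability $\pi=1/(4M)$. Let $J$ be the graph on $Z$ whose edges are the linked pairs $\{u,z\}\subseteq Z$ with $C_{uz}\cap Z\subseteq\{u,z\}$. Each linked pair becomes an edge of $J$ with probability at least $\pi^2/2$.

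If $uz$ is an edge of $J$ and $v\in\Gamma_{uz}$, then every maximizer of $\theta_{z'}(v)$ over $z'\in Z$ belongs to $\{u,z\}$. Hence edges of $J$ with no common endpoint have disjoint sets $\Gamma$.

Suppose that $J$ contains a subdivision of $K_h$ in which every edge is replaced by a path with at least three edges. For each branch vertex $a$, let $X_a$ be the union of the sets $\Gamma$ of the subdivision edges at $a$. For two branch vertices $a,b$, let $W_{ab}$ be the union of the sets $\Gamma$ along the $a$--$b$ path, omitting its first and last edges. All these sets are connected in $G$. The sets $X_a$ are pairwise disjoint, and so are the sets $W_{ab}$. Moreover, $W_{ab}$ meets $X_a$ and $X_b$ and no other $X_c$. Joining each pair $X_a,X_b$ by a shortest path inside $W_{ab}$ gives a $K_h$ minor of $G$, a contradiction.

By Fact~\ref{fact:mader}, $J$ has $O(|Z|)$ edges. Taking expectations, the number of linked pairs is $O(\pi n/\pi^2)=O(nM)$.
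\end{proof}

\subsection{The partition}

Let $k\ge16$ be a power of two. Apply Lemma~\ref{lem:round} to the vectors $a_{v,i}=F_v^{t_i,k}$ for $0\le i\le\log k$. Its hypothesis holds at level $0$, where $R(v,v)\ge1/(1+t_0d)=\frac45$ and so $F_v(v)\ge\frac45-\frac3{16}$. Let $\cP_k$ be the partition into label classes, and let $p_k(e)$ be the probability that it cuts the edge $e$.

Write $B_v^k=D_v^{k/(4d),\,k}$. By Lemma~\ref{lem:basic}(a), reading $B_v^k$ suffices to compute the label of $v$ for any random string.

\begin{lemma}\label{lem:partition}
The parts of $\cP_k$ have at most $k$ vertices, and the following hold.
\begin{enumerate}
\item[(a)] $\sum_ep_k(e)^2=O(n\log^4k/k)$. Hence $\cP_k$ cuts $O(n\log^2k/\sqrt k)$ edges in expectation.
\item[(b)] Let $k'\ge k$ be a power of two, and let $v$ be uniformly random. We can list $\cP_k(v)$ and read $B_w^{k'}$ for every $w\in\cP_k(v)$ with $O(k'\log^2k')$ queries in expectation.
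\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix an endpoint $v_e$ of each edge $e$. By Lemma~\ref{lem:round} and Cauchy--Schwarz,
\[
\sum_ep_k(e)^2\le64(\log k+1)\sum_{i=0}^{\log k}\ \sum_{e:\,i(v_e)\le i}\gamma^{t_i,k}(e)^2.
\]
For $i=\log k$, the inner sum is $O(n\log k/k)$ by Lemma~\ref{lem:smooth}. Now let $i<\log k$. Every edge in the inner sum has $\|F_{v_e}^{t_{i+1},k}\|_1<\frac14$. Take $\eta$ from Lemma~\ref{lem:local} with parameters $t_{i+1}=2t_i$ and $k$. Then $\eta(v_e)\ge1$ for all these edges. Lemma~\ref{lem:smooth}, with parameter $t_i$ and this $\eta$, bounds the inner sum by $O(n\log^2k/k)$. This proves the first statement, and the second follows by Cauchy--Schwarz.

(b) Compute the label $(i,u)$ of $v$, and then the set $S=\{w:x_u^{t_i,k}(w)>1/k\}$. By Lemma~\ref{lem:basic}(b), every vertex with label $(i,u)$ lies in $S$. In particular, parts have at most $k$ vertices. Read the set
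\[
U(i,u)=B_u^{k'}\cup\bigcup_{w\in S}B_w^{k'}.
\]
It contains everything read so far, and it lets us compute the labels of all vertices of $S$.

By Lemma~\ref{lem:basic}(b) again, every $w\in S$ has $x_w^{t_i,k}(u)>0$, and so $u\in B_w^{k'}$. Hence $U(i,u)\subseteq N(u)$, where $N$ is defined with parameters $k'/(4d)$ and $k'$. The probability that the label of $v$ names a given vertex $u$ is at most
\[
\frac4n\sum_i\sum_vF_v^{t_i,k}(u)\le\frac{4(\log k+1)}n,
\]
because the columns of $R$ sum to $1$. Lemma~\ref{lem:overlap} now gives $\E|U(i,u)|=O(k'\log^2k')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
Choose $k=\Theta(\eps^{-2}\log^4\frac1\eps)$ so that $\cP_k$ cuts at most $\eps n/2$ edges in expectation. Let $Q=O(k\log^2k)$ be the bound on $\E|U(i,u)|$ for $k'=k$.

If $|U(i,u)|>2dQ/\eps$, split the class of the label $(i,u)$ into singletons. Otherwise, split it into its connected components. This rule depends only on the label, so all calls are consistent. By Markov's inequality, the first case affects at most $\eps n/(2d)$ vertices in expectation, and so cuts at most $\eps n/2$ further edges. The second case cuts none.

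A call runs the procedure of Lemma~\ref{lem:partition}(b), and stops as soon as it has read more than $2dQ/\eps$ vertices. Both query bounds follow. The computation consists of solving $\mathrm{poly}(k)$ linear systems of size at most $k$ and finding winners.
\end{proof}

\section{Estimating graph parameters}\label{sec:estimate}

Call a graph parameter $f$ \emph{additive Lipschitz} if it is additive over disjoint unions and changes by at most $1$ when an edge is deleted. The independence number, vertex cover number, domination number, matching number, and maximum cut size are examples.

\begin{theorem}\label{thm:estimate}
Let $f$ be additive Lipschitz. There is an algorithm that, given query access to a $K_h$-minor-free graph $G$, estimates $f(G)$ to within $\eps n$ with probability at least $2/3$. It makes $O(\eps^{-2}\log^8\frac1\eps)$ queries, and evaluates $f$ only on graphs with $O(\eps^{-2}\log^4\frac1\eps)$ vertices.
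\end{theorem}

\begin{proof}
For a partition $\cP$, let $f(\cP)=\sum_{P\in\cP}f(G[P])$. Let $\cQ_j=\cP_{2^j}$ for $j\ge4$, and let $\cQ_3$ be the partition into singletons. Put $\Phi_j=\E f(\cQ_j)/n$. The value $\Phi_3=f(K_1)$ is known. By Lemma~\ref{lem:partition}(a), we can choose $m$ with $2^m=\Theta(\eps^{-2}\log^4\frac1\eps)$ so that $|\Phi_m-f(G)/n|\le\eps/2$. It remains to estimate $\sum_{j=4}^m(\Phi_j-\Phi_{j-1})$.

\emph{One sample.}
Let $(a,b)$ be $(j,j-1)$ or $(j-1,j)$. Draw $\cQ_a$ and a uniform vertex $v$, and let $P=\cQ_a(v)$. Let $Y_{a,b}$ be the average, over $2^j$ independent draws of $\cQ_b$, of
\begin{equation}\label{eq:sample}
\frac1{|P|}\Big(f(G[P])-\sum_{S\in\cQ_b}f(G[P\cap S])\Big).
\end{equation}
A part $P$ is selected with probability $|P|/n$. Hence $\E Y_{a,b}=\Phi_a-\E f(\cQ_a\wedge\cQ_b)/n$, where $\wedge$ denotes the common refinement of two independent partitions. The subtracted term is symmetric in $a$ and $b$, so
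\[
\E Y_{j,j-1}-\E Y_{j-1,j}=\Phi_j-\Phi_{j-1}.
\]
Once $B_w^{2^j}$ has been read for all $w\in P$, we can draw the restriction of $\cQ_b$ to $P$ any number of times without further queries. By Lemma~\ref{lem:partition}(b), one sample of $Y_{a,b}$ costs $O(2^jm^2)$ queries in expectation. For $a=3$, the sample is $0$ and needs no queries.

\emph{Variance.}
Let $p(e)$ be the probability that $\cQ_b$ cuts $e$. The Lipschitz property and Cauchy--Schwarz give
\[
\E[Y_{a,b}\mid P]^2\le\Big(\frac1{|P|}\sum_{e\subseteq P}p(e)\Big)^2\le\frac d{|P|}\sum_{e\subseteq P}p(e)^2.
\]
The quantity~\eqref{eq:sample} has absolute value at most $d$, so the variance of $Y_{a,b}$ given $P$ is at most $d^2/2^j$. Averaging over $P$ and applying Lemma~\ref{lem:partition}(a), we get
\[
\E Y_{a,b}^2\le\frac dn\sum_ep(e)^2+\frac{d^2}{2^j}=O\Big(\frac{m^4}{2^j}\Big).
\]
For $b=3$, this bound is immediate because $j=4$.

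\emph{Investing the work.}
Let $C$ be a large constant. For each $j$, estimate $\E Y_{j,j-1}$ and $\E Y_{j-1,j}$ from $\lceil Cm^5/(2^j\eps^2)\rceil$ independent samples each. The resulting estimate of $\Phi_m$ is unbiased and has variance $O(\eps^2/C)$. By Chebyshev's inequality, its error is at most $\eps/2$ with probability at least $9/10$. We output $n$ times this estimate.

The expected number of queries is $\sum_jO(m^7/\eps^2+2^jm^2)=O(m^8/\eps^2)$. Stopping at ten times this bound adds at most $1/10$ to the failure probability.
\end{proof}

\section{Lower bounds}\label{sec:lower}

The first two bounds below are standard. They show that Theorems~\ref{thm:oracle} and~\ref{thm:estimate} have the optimal exponent. The third follows from the hard instances of~\cite{PPRV26}.

\begin{theorem}\label{thm:lower}
The following hold for $d\ge4$ and $n$ sufficiently large in terms of $\eps$.
\begin{enumerate}
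\item[(a)] Let $f$ be additive Lipschitz with $|f(K_2)-2f(K_1)|=1$, as in all five examples above. Estimating $f$ to within $\eps n$ on planar graphs requires $\Omega(\eps^{-2})$ queries.
\item[(b)] Every $\eps$-partition oracle for planar graphs makes $\Omega(\eps^{-2})$ queries in expectation at a random vertex of some input.
\item[(c)] Every $\eps$-tester for planarity makes $\Omega(\frac1\eps\log\frac1\eps)$ queries.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Split the vertices into $n/2$ fixed pairs. Join each pair independently with probability $p\in\{\frac12,\frac12+6\eps\}$. The value of $f$ is concentrated around its mean, and the two means differ by $3\eps n$. An estimator therefore distinguishes the two values of $p$. A query reveals the outcome for only one pair, so $\Omega(\eps^{-2})$ queries are needed.

(b) Take a square grid with randomly named vertices. Every set of $s\le n/2$ vertices has $\Omega(\sqrt s)$ boundary edges. Hence $\E|\cP(v)|^{-1/2}=O(\eps)$, and Jensen's inequality gives $\E|\cP(v)|=\Omega(\eps^{-2})$.

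Let $k$ be the oracle's bound on part sizes. After $q\le k$ queries, it has seen at most $2q+1$ names. Any given unseen name belongs to a vertex within distance $k$ of $v$ with probability $o(1)$ as $n\to\infty$. Parts are connected, so with probability $1-o(1)$ the oracle makes at least $(|\cP(v)|-1)/2$ queries.

(c) The proof of~\cite[Theorem~3.1]{PPRV26}, with degree parameter $2$, shows that $\Omega(\frac1\eps\log\frac1\eps)$ queries are needed to distinguish an $n$-cycle from a disjoint union of more than $\eps n$ cycles. Given such an input, delete one fixed vertex and take the Cartesian product with a triangle. The product has maximum degree $4$, and each query to it can be simulated with $O(1)$ queries.

The product of a path and a triangle is planar, whereas the product of a cycle and a triangle is not. Thus the first kind of input yields a planar graph. The second yields at least $\eps n$ nonplanar components on fewer than $3n$ vertices, which is $\eps/3$-far from planar.
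\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:explore}}\label{app:explore}

\begin{algorithm}[h]
\caption{$\explore(\sigma,t,\tau)$}
\begin{algorithmic}[1]
\State $D\gets\emptyset$, $x\gets0$
\While{some $w\notin D$ has $(\sigma-Ax)(w)>\tau$}
\State Read $w$ and add it to $D$
\State $x\gets R_D(\sigma-\tau\one)$
\EndWhile
\State \Return $D,x$
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:explore}]
Let $r=\sigma-Ax$. Both $x$ and $r$ can be computed from $\sigma$ and the adjacency lists of $D$. At all times, $r=\tau$ on $D$.

When $w$ is added, $x$ increases by $(r(w)-\tau)R_{D\cup\{w\}}\delta_w$. By Fact~\ref{fact:min}, this vector is nonnegative, and it is positive at $w$. So $x\ge0$ and its support is exactly $D$. Outside $D$, we have $Ax\le0$ and hence $r\ge0$.

The columns of $A$ sum to $1$, so $\|x\|_1+\|r\|_1=\|\sigma\|_1$. Therefore $\tau|D|\le\|\sigma\|_1$. When the loop ends, $r\le\tau\one$.
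\end{proof}

\section{Testing general minor-closed properties}\label{app:general}

Some minor-closed properties, such as having genus at most one, are not closed under disjoint unions. The following reduction handles them.

\begin{corollary}
Every minor-closed property $\Pi$ can be $\eps$-tested on graphs with $n\ge\eps^{-4}$ vertices using $O(\eps^{-2}\log^6\frac1\eps)$ queries, where the constant depends on $d$ and $\Pi$.
\end{corollary}

\begin{proof}
The property has a finite list $\mathcal H$ of forbidden minors~\cite{RS04}. If $\mathcal H$ is empty or contains an edgeless graph, testing is trivial. Otherwise, a \emph{choice} $C$ selects, for each $H\in\mathcal H$, a component $C_H$ with at least one edge. Let $\Pi_C$ be the class of graphs that have no $C_H$ as a minor. Then $\Pi_C\subseteq\Pi$, and Theorem~\ref{thm:tester} applies to $\Pi_C$, with $h$ chosen so that all graphs in $\Pi$ are $K_h$-minor-free.

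For each of the $O(1)$ choices in turn, run the $\eps/2$-tester for $\Pi_C$. Each run sees $G$ with all edges at previously read vertices deleted. Accept if some run accepts. Increase the sample sizes and the query cutoff by constant factors, so that the error events below have total probability at most $1/3$.

Suppose that $G$ is $\eps$-far from $\Pi$. Only $\tilde O(\eps^{-2})\le\eps n/2$ edges are ever deleted. Each run therefore sees a graph that is $\eps/2$-far from its class $\Pi_C$, and it is unlikely to accept.

Suppose that $G\in\Pi$. Each run sees a $K_h$-minor-free graph, so it is unlikely to fail in Step~\ref{step:mass} or to reach its cutoff. If neither happens and all runs reject, then the run for each choice $C$ has found a minor $C_H$ for some $H$. Mark one such pair $(H,C_H)$ per run. The connected subgraphs that realize these minors are disjoint, because vertices read in earlier runs are isolated in later ones.

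Some $H$ must have all its nontrivial components marked. Otherwise, there would be a choice consisting only of unmarked components, and its run would have marked one of them. Unread vertices supply the isolated vertices of $H$. So $H$ is a minor of $G$, a contradiction.
\end{proof}

\end{document}
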